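\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\rm(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Lm}{\mathsf L}
\newcommand{\Rm}{\mathsf R}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Hom}{Hom}
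\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}

\title{Semiorthogonal decompositions of higher-dimensional blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all semiorthogonal decompositions of the following varieties, in every dimension:\\
- Blow-ups of finitely many points on a variety with globally generated canonical bundle.\\
- Blow-ups of a smooth connected centre in a variety with finite Albanese morphism, for instance an abelian variety.\\
Each decomposition arises from Orlov's blow-up formula by mutating and grouping components. Hence these derived categories have the Jordan--H\"older property and contain no phantoms. More generally, blowing up points outside the canonical base locus never creates a phantom.
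\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Semiorthogonal decompositions go back to Bondal and Kapranov \cite{BK89}, and their role in birational geometry begins with Orlov's formula \cite{Orl92}. Let $\pi\colon X\to Y$ be the blow-up of a smooth complex projective variety along a smooth centre $C$ of codimension $c$, with exceptional divisor $E$. Then
\begin{equation}\label{eq:orlov}
\D(X)=\langle \pi^*\D(Y),\D(C)_0,\dots,\D(C)_{c-2}\rangle ,
\end{equation}
where $\D(C)_j$ is embedded by pulling back to $E$, twisting by $\cO_E(j)$ and pushing forward. This formula underlies the expectation that decompositions reflect the minimal model program \cite{BO95}, and the proposal to detect irrationality through their components \cite{Kuz16}.

It is much harder to show that a variety has no decompositions besides the expected ones. The Jordan--H\"older property can fail: two decompositions with indecomposable components may have different components \cite{BGS14,Kuz13}. There are also \emph{phantoms}, that is, nonzero admissible subcategories with $K_0=0$, and Krah found one on a blow-up of $\PP^2$ at ten points \cite{Kra24}. On the positive side, many minimal varieties admit no decomposition at all \cite{KO15,Pir23b}. Pirozhkov \cite{Pir23a} classified the admissible subcategories of $\D(\PP^2)$ and those supported on a $(-1)$-curve in a surface; see \cite{Kri26} for more general exceptional loci on surfaces. Nordskova and Van den Bergh \cite{NVdB24} treated full exceptional collections on Fano threefolds of Picard rank one. As far as we know, the effect of blowing up a single point has remained open in every dimension $n\geq3$. For example, it was not known whether the blow-up of an abelian threefold at a point contains a phantom.

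This paper settles the question in all dimensions for points outside the canonical base locus.

\subsection{Main applications}

By \emph{grouping} we mean replacing consecutive components of a decomposition by the subcategory they generate.

\subsubsection*{Blow-ups of points}

\begin{theorem}[\textbf{Points outside the canonical base locus}]\label{thm:points}
Let $Y$ be a smooth projective variety of dimension at least two, and let $X$ be its blow-up at finitely many distinct points outside the base locus of $|K_Y|$. Every semiorthogonal decomposition of $\D(X)$ is obtained by mutations and grouping from one of the form
\[
\langle \pi^*\cB_1,\dots,\pi^*\cB_l,\ \text{the sheaves }\cO_E(j)\rangle .
\]
Here $\D(Y)=\langle\cB_1,\dots,\cB_l\rangle$, the divisor $E$ runs over the exceptional divisors, and $0\leq j\leq\dim Y-2$.
\end{theorem}

\begin{corollary}\label{cor:points}
In this situation every phantom in $\D(X)$ is pulled back from $\D(Y)$. If $\omega_Y$ is globally generated, then $\D(X)$ has no phantoms, and all its decompositions into indecomposable components are related by mutations. In particular it has the Jordan--H\"older property.
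\end{corollary}

Krah's example shows that the hypothesis on the base locus cannot be dropped. We do not treat infinitely near points.

\subsubsection*{Blow-ups of arbitrary centres}

\begin{theorem}[\textbf{Varieties with finite Albanese morphism}]\label{thm:alb}
Let $Y$ be a smooth projective variety with finite Albanese morphism, and let $X$ be its blow-up along a smooth connected subvariety $C$ of codimension $c\geq2$. Every semiorthogonal decomposition of $\D(X)$ is obtained from \eqref{eq:orlov} by mutations and grouping. In particular $\D(X)$ has the Jordan--H\"older property and contains no phantoms.
\end{theorem}

\subsection{Subcategories supported on the exceptional divisor}

Both results follow from a local statement, which makes no assumption on the variety being blown up.

\begin{theorem}\label{thm:main}
Let $X$ be the blow-up of a point on a smooth projective variety of dimension $n\geq3$, with exceptional divisor $E$. Let $\cA_1,\dots,\cA_m$ be a semiorthogonal sequence of admissible subcategories of $\D(X)$ supported on $E$. Then there are a mutation $\langle\cB,E_1,\dots,E_{n-1}\rangle$ of \eqref{eq:orlov}, with $E_i$ exceptional, and integers $0\leq i_0\leq\dots\leq i_m=n-1$ such that
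\[
\cA_s=\langle E_{i_{s-1}+1},\dots,E_{i_s}\rangle\qquad\text{for all }s .
\]
\end{theorem}

For $n=2$ the same statement is the theorem of \cite{Pir23a} on $(-1)$-curves. To prove it for $n\geq3$ we replace $X$ by the blow-up of $\CC^n$ at the origin, which has linear symmetries. An admissible subcategory $\cA$ then defines an autoequivalence $T_\cA$ on the total space of the canonical bundle. We analyse it in two steps.

\textbf{Step 1} (Proposition~\ref{prop:word}). By examining highest weights for a subgroup $\SL_2$, we show that $T_\cA$ acts like a word in a free group of spherical twists. Such a word is a loop in a disc with $n$ punctures.

\textbf{Step 2} (Propositions~\ref{prop:simple} and~\ref{prop:standard}). We show that this loop is a power of a simple one. The obstruction to a self-intersection is a nonzero composition of highest weight morphisms. Simple loops correspond to mutations of \eqref{eq:orlov}.

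Several ideas come from earlier work. Studying an admissible subcategory through its twist is due to Pirozhkov \cite{Pir23a}, building on Addington \cite{Add16}. Free groups of spherical twists and their Hurwitz action are used in \cite{NVdB24}, and gradings are used to recognise simple loops in \cite{Lic16}. The gaps between simple arcs are those of McShane \cite{McS98}. Symmetries of a linear model of a formal neighbourhood are exploited in \cite[Section~4]{Che25}, from which we also take the Krull--Schmidt argument in Lemma~\ref{lem:type}.

\subsection{Organization of the paper}
Section~\ref{sec:pre} sets up the local model and the twists. Section~\ref{sec:weights} carries out Step~1. Section~\ref{sec:arcs} carries out Step~2 and proves Theorem~\ref{thm:main}. Section~\ref{sec:app} deduces the global results.

\section{Preliminaries}\label{sec:pre}

We work over $\CC$. We write $\D(X)$ for the bounded derived category of coherent sheaves, and $\D_E(X)$ for the objects supported on $E$. All functors are derived, and we use dg enhancements to form functorial cones. In $\langle\cA,\cB\rangle$ there are no morphisms from $\cB$ to $\cA$. Left and right mutations are denoted by $\Lm$ and $\Rm$. Until Section~\ref{sec:app} we fix $n\geq3$ and put $r=n-1$.

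\subsection{Standard decompositions}

Let $X$ be the blow-up of a point on a smooth $n$-fold $Y$.

\begin{definition}
A \emph{standard decomposition} is a mutation of $\langle\pi^*\D(Y),\cO_E,\dots,\cO_E(r-1)\rangle$. It consists of $r$ exceptional objects and one \emph{big component}, equivalent to $\D(Y)$. A \emph{standard subcategory} is one generated by consecutive exceptional objects of a standard decomposition.
\end{definition}

The Serre functor of $\D_E(X)$ is $-\otimes\omega_X[n]$. So if $\D(X)=\langle\cA,F,\cA'\rangle$ with $F\in\D_E(X)$ exceptional, then
\begin{equation}\label{eq:serre}
\Lm_\cA F\simeq\Rm_{\cA'}F\otimes\omega_X\quad\text{up to shift.}
\end{equation}
This expresses a mutation through the big component by mutations through exceptional objects and the Serre functor. Hence the exceptional objects of standard decompositions depend only on the category $\D_E(X)$ and its objects $\cO_E(j)$.

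Let $X_0$ be the blow-up of $\CC^n$ at the origin. The formal completions of $X$ and $X_0$ along $E$ are isomorphic, so $\D_E(X)\simeq\D_E(X_0)$ by \cite[Corollary~2.9]{Orl11}. If $X$ is projective, an admissible subcategory of $\D(X)$ is saturated \cite{BK89}. If it is supported on $E$, its objects have finite-dimensional $\Hom^*$ to and from every object of $\D(X_0)$, so it is admissible in $\D(X_0)$. It therefore suffices to prove Theorem~\ref{thm:main} for $X_0$. We write $\omega=\omega_{X_0}$.

\subsection{The local model and its flop}

Grade $S=\CC[x_1,\dots,x_n,p,z]$ by $\deg x_i=1$, $\deg p=-1$ and $\deg z=-r$. Consider the open substacks
\[
Z^+=\{x\neq0\},\qquad Z=\{(p,z)\neq0\}
\]
of $[\Spec S/\mathbb G_m]$. The first is the total space of $\omega=\cO(-r)$ over $X_0$. Its zero section is $i\colon X_0=\{z=0\}\hookrightarrow Z^+$, and $E=\{p=z=0\}$. The second is the total space of $\cO_\PP(-1)^{\oplus n}$ over the weighted projective stack $\PP=\PP(1,r)=\{x=0\}$, and $\cO(1)|_\PP=\cO_\PP(-1)$.

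On both stacks $\mathrm R\Gamma(\cO(j))=S_j$ for $|j|<n$, and Koszul complexes show that $\cO,\dots,\cO(n-1)$ generate. Let $\cW$ be the category generated by these line bundles on $[\Spec S/\mathbb G_m]$. Restriction gives equivalences $\D(Z^+)\simeq\cW\simeq\D(Z)$, as in \cite{Seg11}. They are linear over $S_0$, so they identify $\D_E(Z^+)$ with $\D_\PP(Z)$.

Let $G=\SL_2\times\mathbb G_m$ act on $S$, with $\SL_2$ acting on the span of $x_1,x_2$ and $\mathbb G_m$ scaling only $z$. We say \emph{weight} for the diagonal torus of $\SL_2$ and \emph{level} for $\mathbb G_m$. We normalise so that $x_1,x_2$ have weights $1,-1$ and $z$ has level $-1$. Subscripts denote weight spaces, superscripts denote level spaces, and $\{w\}$ raises levels by $w$. The equivalence above is equivariant, and we work in
\[
\cC=\D^G_E(Z^+)=\D^G_\PP(Z).
\]
We write $M\sim N$ if $M\simeq N\{w\}[s]$ for some $w,s$. We write $H(M,N)$ for the sum of all non-equivariant groups $\Hom(M,N[s])$. It is a finite-dimensional graded representation of $G$. The volume form of $Z$ has level $-1$, so Serre duality gives, up to cohomological shift,
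\begin{equation}\label{eq:dual}
\big(H(M,N)^w\big)^\vee\simeq H(N,M)^{1-w}\quad\text{as representations of }\SL_2 .
\end{equation}

An object is \emph{pure of level $w$} if it has the form $i_*A\{w\}$ with $A\in\D_E^{\SL_2}(X_0)$. We usually write $A$ for $i_*A$. For two such objects of level $0$,
\begin{equation}\label{eq:pure}
H(A,B)=\Hom^*_{X_0}(A,B)\oplus\Hom^*_{X_0}(A,B\otimes\omega)[-1]\{1\}.
\end{equation}

On $Z$ define the sheaves
\[
k_j=\cO(j+r)|_\PP\quad(j\in\ZZ),\qquad k_\infty=\cO_\PP/(z).
\]
For finite $j$ the sheaf $k_j$ is spherical. Let $T_jM=\Cone(H(k_j,M)\otimes k_j\to M)$ be its twist \cite{ST01}. Then $T_jk_j\simeq k_j\{1\}[-n]$.

\begin{lemma}\label{lem:window}
We have $\pi^*\cO_0\simeq k_\infty$ and $\cO_E\sim k_1$. Tensoring with $\cO(1)$ on $Z^+$ corresponds to $M\mapsto T_1^{-1}(M(1))$ on $Z$. Consequently $\cO_E(j)\sim T_1^{-1}\cdots T_j^{-1}k_{j+1}$ for $j\geq0$, and tensoring with $\omega$ on $Z^+$ corresponds to $M\mapsto(T_r\cdots T_1M)(-r)$ on $Z$.
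\end{lemma}

\begin{proof}
The Koszul complex of $px_1,\dots,px_n,z$ lies in $\cW$. It restricts to $\pi^*\cO_0$ on $Z^+$ and to $k_\infty$ on $Z$. For $M=\cO_E$ and for $M=k_1$, the space $\Hom^*(\cO(j),M)$ is a line for $j=0$ and vanishes for $0<j<n$. So both correspond to the same simple module over the endomorphism algebra of $\bigoplus_{j=0}^{n-1}\cO(j)$.

The next claim is the usual window shift \cite{Seg11,HLS16}. Let $K=\cO(n)|_{\{x=0\}}$ on $[\Spec S/\mathbb G_m]$, and let $F\in\cW$. The fibre of $F(1)\to\Hom^*(F(1),K)^\vee\otimes K$ lies in $\cW$, and this $\Hom^*$ does not change on restricting to $Z$. Both facts are checked on $F=\cO(j)$, using the Koszul resolution of $K$. The fibre restricts to $F(1)$ on $Z^+$ and to $T_1^{-1}(F(1))$ on $Z$. The last formulas follow by iteration, since $k_j(1)=k_{j+1}$.
\end{proof}

\subsection{The twist of an admissible subcategory}

Let $\cA\subset\D(X_0)$ be admissible and supported on $E$, and let $\pr$ be the right adjoint of its inclusion. Choose generators $A_0$ of $\cA$ and $B_0$ of $\cA^\perp$. The condition $\Hom^*(gA_0,B_0)=0$ is open in $g\in\SL_2$ and holds at the identity. A nonempty open set generates $\SL_2$ as a semigroup, so $\SL_2$ preserves $\cA$. This is the rigidity argument of \cite{KO15}.

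By Elagin's descent theorem \cite{Ela12}, a semiorthogonal decomposition preserved by a linearly reductive group induces one of the equivariant category, compatibly with the forgetful functor. So both projections onto $\cA$ act on equivariant objects. For $M\in\cC$ put
\[
R_\cA M=\pr(i^!M),\qquad T_\cA M=\Cone(i_*R_\cA M\to M).
\]
The object $i_*R_\cA M$ is a direct sum of pure objects from $\cA$, because $\mathbb G_m$ acts trivially on $X_0$.

The functor $i_*$ is spherical, and its cotwist is a shift of the Serre functor. The restriction of such a functor to an admissible subcategory is again spherical \cite[Proposition~2.1]{Add16}, and its twist factors along semiorthogonal decompositions \cite[Section~4]{HLS16}. These constructions commute with forgetting equivariance and with tensoring by representations. Thus $T_\cA$ is an autoequivalence of $\cC$ that preserves the representations $H(M,N)$, and
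\begin{equation}\label{eq:product}
T_{\langle\cA_1,\cA_2\rangle}\simeq T_{\cA_1}T_{\cA_2}.
\end{equation}
If $\cA$ is generated by one exceptional object, $T_\cA$ is the spherical twist along it.

\begin{lemma}\label{lem:twist}
Let $F$ be pure of level $0$.
\begin{enumerate}
\item If $F\in\cA$, then $T_\cA^mF$ is a pure object from $\cA$ of level $m$, for all $m\in\ZZ$. If $F\in{}^\perp\cA$, then $T_\cA F\simeq\Lm_\cA F$.
\item If $T_\cA^mF$ is pure for some $m$ with $|m|\geq2$, then $F\in\cA$ or $R_\cA F=0$.
\item $T_\cA$ fixes every class of $K_0(\D_\PP(Z))$ in the radical of the Euler form.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=T_\cA$ and $\sigma=\pr(-\otimes\omega)$. On $\cA$ the functor $\sigma$ is a shift of the Serre functor, hence an equivalence. Part (i) follows from $R_\cA F=\pr F\oplus\sigma F[-1]\{1\}$.

For (ii), exchanging $F$ and $T^mF$ lets us assume $m\geq2$. For $M\in\cC$ let $M^w$ be the level $w$ part of its pushforward to $X_0$. Then $(i^!M)^w$ is the fibre of $z\colon M^w\to M^{w-1}\otimes\omega$. Hence $(TM)^w=\Lm_\cA M^w$ if $M^{w-1}=0$, and $(TM)^w=\sigma M^{w-1}$ if $M^w=0$. So $(T^mF)^0=\Lm_\cA F$ and $(T^mF)^m=\sigma^mF$. Suppose $F\notin\cA$. Purity forces $\sigma F=0$, so $TF$ lives in level $0$. Then $(T^mF)^{m-1}=\sigma^{m-1}\Lm_\cA F$ vanishes too, so $\sigma\Lm_\cA F=0$. Therefore $R_\cA TF=0$. It follows that $TF\simeq F$ and $R_\cA F=0$.

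For (iii), let $v$ be in the radical and let $A_j$ be the left projection of $\cO_{X_0}(j)$ to $\cA$. Then $\chi(\cO_{X_0}(j),R_\cA v)=\chi(i_*A_j,v)=0$ for all $j$. So $R_\cA v=0$ in $K_0(\D_E(X_0))=K_0(E)$.
\end{proof}

\section{Highest weights}\label{sec:weights}

In this section we work on $Z$. Let $Z'=\{x_1=x_2=0\}$, let $q\colon Z\to Z'$ be the projection, and write $H'$ for $\Hom^*$ on $Z'$.

\subsection{Heights and types}

For $M\in\cC$ the complex $q_*M$ is coherent and splits into weight spaces $M_a$. The Weyl element gives natural isomorphisms $M_{-a}\simeq M_a$, which we use without comment. The \emph{height} $\hgt M$ is the largest $a$ with $M_a\neq0$, and this $M_a$ is the \emph{top} of $M$. We use the same words for representations of $G$. We say that $M$ has \emph{type} $j\in\ZZ\cup\{\infty\}$ if its top is $W\otimes k_j$ for a nonzero vector space $W$, graded by degree and level.

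\begin{lemma}\label{lem:top}
Suppose $\hgt M\leq a$ and $\hgt N\leq b$. Then $\hgt H(M,N)\leq a+b+1$, and
\begin{equation}\label{eq:top}
H(M,N)_{a+b+1}\simeq H'(M_{-a},N_b(1))[-1]
\end{equation}
naturally in $M$ and $N$. Moreover $H(M,N)_{a+b}$ is the limit of a spectral sequence with first page
\begin{multline*}
H'(M_{-a},N_b)\to H'(M_{-a},N_{b-1}(1))\oplus H'(M_{1-a},N_b(1))\\ \to H'(M_{-a},N_b(2)).
\end{multline*}
The first arrow is $\varphi\mapsto(x_2\varphi,-\varphi x_2)$, and the edge map to $H'(M_{-a},N_b)$ is induced by $q_*$.
\end{lemma}

\begin{proof}
The Koszul resolution of the diagonal of $q$ writes $\mathrm{RHom}_Z(M,N)$ as the totalisation of
\[
\mathrm{RHom}(q_*M,q_*N)\to\mathrm{RHom}(q_*M,q_*N(1))^{\oplus2}\to\mathrm{RHom}(q_*M,q_*N(2)),
\]
where the maps are commutators with $x_1$ and $x_2$. In weight $m$, the outer terms consist of maps raising weights by $m$. The two middle terms consist of maps raising weights by $m+1$ and $m-1$. Now take $m\geq a+b$.
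\end{proof}

For the zero section $\iota\colon\PP\to Z'$ and $F,F'\in\D(\PP)$ we have
\begin{equation}\label{eq:zero}
H'(\iota_*F,\iota_*F')=\bigoplus_{m=0}^{n-2}\Lambda^m\CC^{n-2}\otimes\Hom^*_\PP(F,F'\otimes\cO_\PP(-m))[-m].
\end{equation}
A triple $(i,j,l)$ of distinct elements of the circle $\ZZ\cup\{\infty\}$ is \emph{decreasing} if, moving downwards from $i$, one meets $j$ before $l$. Otherwise it is \emph{increasing}.

\begin{lemma}\label{lem:table}
Let $i,j,l\in\ZZ\cup\{\infty\}$.
\begin{enumerate}
\item For finite $j$, we have $H'(k_j,k_j)=\CC$ and $H'(k_j,k_j(1))=0$, and $H'(k_j,k_j(2))$ is a line of level $1$.
\item For $i\neq j$ the space $H'(k_i,k_j(1))$ is nonzero. It has a single level if $i$ or $j$ is $\infty$. For finite $i,j$ it is a line exactly when $|i-j|=1$. If $0<|i-j|\leq2$, its only level is $0$ when $i>j$, and $1$ when $i<j$.
\item Let $(i,j,l)$ be decreasing with $j$ finite. There are homogeneous classes $f\in H'(k_i,k_j(1))$ and $f'\in H'(k_j,k_l(1))$ with $f'f\neq0$, such that the sum of their levels occurs in $H'(k_i,k_l(1))$.
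\end{enumerate}
\end{lemma}

\begin{proof}
The groups $H^0(\cO_\PP(d))$ have bases of monomials in $p,z$. The groups $H^1(\cO_\PP(d))$ have bases of monomials with both exponents negative, and vanish for $d>-n$. With \eqref{eq:zero} this gives (i), and (ii) for finite indices. In particular $H'(k_i,k_j(1))$ contains the class $p^{i-j-1}$ of level $0$ if $i>j$. It contains the class $z^{-1}p^{i-j}$ of level $1$, in the summand $m=n-2$, if $i<j$. The sheaf $k_\infty$ lives at the point with stabiliser $\mu_r$. So if one index is $\infty$, exactly one of the $r$ summands of \eqref{eq:zero} is nonzero, and it has a single level.

For (iii) with finite indices we have $i>j>l$, or $j<i<l$, or $i<l<j$. Take the classes just listed. Their product is $p^{i-l-2}$ in the first case and $z^{-1}p^{i-l-1}$ in the other two. If $i=\infty$ then $j>l$, and we take $f'=p^{j-l-1}$ and any homogeneous $f\neq0$. This works because $p$ is invertible near the support of $k_\infty$. The case $l=\infty$ is the same, with $f=p^{i-j-1}$.
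\end{proof}

By \eqref{eq:top} and part (ii),
\begin{equation}\label{eq:different}
\hgt H(M,N)=\hgt M+\hgt N+1\quad\text{if $M$ and $N$ have different types.}
\end{equation}

\begin{lemma}\label{lem:type}
If $M\neq0$ and $\hgt H(M,M)\leq2\hgt M$, then $M$ has type $j$ for some finite $j$.
\end{lemma}

\begin{proof}
Let $N$ be the top of $M$. By \eqref{eq:top} we have $H'(N,N(1))=0$, so $x_3,\dots,x_n$ act on $N$ by zero. We argue as in \cite[Section~4.3]{Che25}. The Koszul complex gives
\[
\iota_*\iota^*N\simeq\bigoplus_m\Lambda^m\CC^{n-2}\otimes N(-m)[m].
\]
Let $\rho\colon Z'\to\PP$ be the projection and put $F=\rho_*N$. Applying $\iota_*\rho_*$ leaves the left side unchanged and replaces $N$ by $\iota_*F$ on the right. The Krull--Schmidt property now gives $N\simeq\iota_*F$.

By \eqref{eq:zero}, the object $F^\vee\otimes F$ is right orthogonal to $\cO_\PP(1),\dots,\cO_\PP(n-1)$. The collection $\cO_\PP,\dots,\cO_\PP(n-1)$ is full and exceptional, so $F^\vee\otimes F\simeq\Hom^*(F,F)\otimes\cO_\PP$. Thus $\Hom^*(F,F)$ maps isomorphically to the endomorphism algebra of each fibre of $F$, which is a graded matrix algebra. Matrix units then split $F$ as a sum of shifts of a single line bundle. Every line bundle on $\PP$ is some $k_j$. So the evaluation map $H'(k_j,N)\otimes k_j\to N$, which respects levels, is an isomorphism.
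\end{proof}

\subsection{The effect of a twist}

Fix $j\in\ZZ$ and $a\geq0$. Consider objects $M$ with $\hgt M\leq a$ and $M_a=W(M)\otimes k_j$, where $W(M)$ may be zero. Then $\hgt H(k_j,M)\leq a$, so $T_j^{\pm1}M$ is again such an object. Put $V(M)=H(k_j,M)_a$. The triangle defining $T_j$ gives a natural exact triangle
\begin{equation}\label{eq:ev}
V(M)\xrightarrow{\ e\ }W(M)\to W(T_jM).
\end{equation}
Also $V(T_j^mM)=V(M)\{m\}$ up to shift.

\begin{lemma}\label{lem:pingpong}
Let $N$ have a type different from $j$, let $m\neq0$, and put $M=T_j^mN$. Then $M$ has type $j$ and height $a=\hgt N+1$. If $|m|\geq2$, then $W(M)$ has at least two levels. If $m<0$, then $e$ is injective on the lowest level of $V(M)$.
\end{lemma}

\begin{proof}
For this $a$ we have $W(N)=0$, and $V=V(N)$ is nonzero by \eqref{eq:different}. By \eqref{eq:ev}, $W(M)$ is an iterated cone of shifts of $V,\dots,V\{m-1\}$ if $m>0$, and of $V\{m\},\dots,V\{-1\}$ if $m<0$. The lowest level occurs in only one of these pieces, and so does the highest. Neither can cancel. For $m<0$ the map from the piece $V\{m\}$ is $e$.
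\end{proof}

\begin{lemma}\label{lem:descent}
If $M\neq0$ and $\hgt H(M,M)\leq1$, then some word in the $T_j^{\pm1}$ takes $M$ to an object of height $0$.
\end{lemma}

\begin{proof}
Let $a=\hgt M\geq1$. By Lemma~\ref{lem:type} the top of $M$ is $W\otimes k_j$. We may assume that the lowest level of $W$ is $0$. Let $s$ be the highest. We show that $W(T_jM)$ has levels in $[1,s]$, or $W(T_j^{-1}M)$ has levels in $[0,s-1]$. Induction on $(a,s)$ then finishes the proof.

Put $U=H'(k_j,M_{a-1}(1))$ and $U'=H'(M_{1-a},k_j(1))$. Lemma~\ref{lem:top} gives the following first pages:
\begin{align*}
H(k_j,M)_a&\colon\quad W\xrightarrow{\ \alpha\ }U\to W\{1\},\\
H(M,k_j)_a&\colon\quad W^\vee\xrightarrow{\ \beta\ }U'\to W^\vee\{1\},\\
H(M,M)_{2a}&\colon\quad W^\vee\otimes W\to(W^\vee\otimes U)\oplus(U'\otimes W)\to W^\vee\otimes W\{1\}.
\end{align*}
The third converges to zero, since $2a>1$. Its outer terms have levels at least $-s$ and $1-s$ respectively. So $U$ has levels at least $0$, and $U'$ has levels at least $-s$. In level $-s$ we get, up to signs, a bijection
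\[
(1\otimes\alpha^0,\ \beta^{-s}\otimes1)\colon(W^s)^\vee\otimes W^0\to\big((W^s)^\vee\otimes U^0\big)\oplus\big(U'^{\,-s}\otimes W^0\big).
\]
Its kernel is $\ker\beta^{-s}\otimes\ker\alpha^0$, so one of the two maps is injective. Counting dimensions, that map is bijective and the target of the other is zero.

Suppose $\beta^{-s}$ is bijective and $U^0=0$. Then $H(M,k_j)_a$ has levels at least $1-s$. By \eqref{eq:dual} and the first row, $V(M)$ has levels in $[0,s]$, and $e$ is bijective in level $0$. So $W(T_jM)$ has levels in $[1,s]$.

Suppose instead that $\alpha^0$ is bijective and $U'^{\,-s}=0$. In the same way $H(M,k_j)_a$ has levels in $[-s,0]$ and maps bijectively to $W^\vee$ in level $-s$. Since $T_j^{-1}M$ is the fibre of $M\to H(M,k_j)^\vee\otimes k_j$, the space $W(T_j^{-1}M)$ has levels in $[0,s-1]$.
\end{proof}

\begin{proposition}\label{prop:word}
Let $\cA\subset\D(X_0)$ be admissible and supported on $E$. There are a word $g$ in the $T_j^{\pm1}$ and integers $u,s$ such that
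\[
T_\cA(wk_j)\simeq gwk_j\{u\}[s]
\]
for all $j\in\ZZ$ and all words $w$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:descent} to $T_\cA(k_1\oplus\dots\oplus k_n)$. We get a word $g$ such that $\theta=g^{-1}T_\cA$ takes $k_1,\dots,k_n$ to objects of height $0$. By the Koszul complex of $p,z$ on $\PP$, the same holds for every $k_j$ with $j\in\ZZ$. Lemma~\ref{lem:type} gives $q_*\theta k_j=W_j\otimes k_{\phi(j)}$ for some $\phi(j)\in\ZZ$.

Compare the weight $1$ parts of $H(k_i,k_j)$ and $H(\theta k_i,\theta k_j)$, using \eqref{eq:top} and Lemma~\ref{lem:table}. We find that $\phi$ is injective, that each $W_j$ is a line, and that $|\phi(j+1)-\phi(j)|=1$. So $\phi$ is monotone and $\theta k_j\simeq k_{\phi(j)}\{u_j\}[s_j]$. If $\phi$ were decreasing, the pairs $(j+1,j)$ would give $u_{j+1}=u_j+1$, while the pairs $(j+2,j)$ would give $u_{j+2}=u_j+1$. Hence $\phi(j)=j+m$ for some $m$, and the pairs $(j+1,j)$ show that $u_j$ and $s_j$ are constant.

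We have $K_0(\D_\PP(Z))=K_0(\PP)=\ZZ[h]/((1-h)(1-h^r))$, where $h$ is the class of $\cO(1)|_\PP$. The Euler form on $Z$ involves the factor $(1-h)^n$, so $v=1+h+\dots+h^{r-1}$ lies in its radical. All $T_j$ fix $v$, and so does $T_\cA$ by Lemma~\ref{lem:twist}(iii). Thus $\pm h^mv=v$, and ranks show that the sign is positive. Since $(h^m-1)v=m(h^r-1)$, we get $m=0$. Finally $\theta T_jM\simeq T_j\theta M$ for all $M$, because $\theta k_j\sim k_j$.
\end{proof}

\section{Pure objects and simple arcs}\label{sec:arcs}

\subsection{The punctured disc}

Let $\Sigma$ be a disc with $n$ punctures and a base point on its boundary. Give it a hyperbolic metric with geodesic boundary and cusps at the punctures. An \emph{arc} is a homotopy class of paths from the base point to a puncture, or equivalently a cusp of the universal cover. The boundary circle of the universal cover, cut at the base point, is ordered from left to right. We call the induced cyclic order \emph{positive}.

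A \emph{system} is a sequence $(\gamma_1,\dots,\gamma_n)$ of simple arcs to the $n$ punctures, meeting only at the base point and listed from left to right. Each arc $\gamma$ gives a loop $t(\gamma)\in\pi_1(\Sigma)$ around its puncture. We orient these loops so that the \emph{Hurwitz move}
\[
(\gamma_i,\gamma_{i+1})\mapsto(t(\gamma_i)\gamma_{i+1},\gamma_i)
\]
takes systems to systems. These moves and their inverses act transitively on systems, and they preserve the boundary loop $\partial=t(\gamma_1)\cdots t(\gamma_n)$.

Fix a system and call its loops $t_\infty,t_r,\dots,t_1$, in this order. We call the first puncture \emph{big} and the others \emph{small}. Define $t_j$ for all $j\in\ZZ$ by $t_{j-r}=t_\infty t_jt_\infty^{-1}$. These elements freely generate the subgroup $\Gamma$ of loops with winding number zero around the big puncture. Let $\pi_1(\Sigma)$ act on isomorphism classes in $\cC$, with $t_j$ acting by $T_j$ and $t_\infty$ by $\otimes\cO_Z(-r)$. By Lemma~\ref{lem:window}, $\partial$ acts as $\otimes\omega$ on $Z^+$.

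Join the big puncture to each small one by disjoint paths running along the fixed system. Their lifts form a tree $\TT$ whose vertices are the cusps. The big vertices are indexed by $w\in\Gamma$ and the small ones by the cosets $w\langle t_j\rangle$. The edge from $w$ to $w\langle t_j\rangle$ has \emph{label} $j$. At the small vertex $w\langle t_j\rangle$, we say that the edge to $wt_j^m$ has \emph{position} $m$; positions are defined up to a common translation.

Take three distinct points, each a vertex or the attracting end of a hyperbolic element, and let $\mu$ be their median in $\TT$. Record the edge from $\mu$ towards each point, and record $\infty$ if the point is $\mu$ itself. The edges at a cusp are ordered along a horocycle, which gives the following rule.
\begin{equation}\label{eq:order}
\begin{minipage}{0.85\textwidth}
The triple is positive if and only if the labels are decreasing (for $\mu$ big), or the positions are increasing (for $\mu$ small).
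\end{minipage}
\end{equation}
The first orientation is read from the order $\infty,r,\dots,1$ of the fixed system. The second is read from the positive triple $(t(\gamma_i)\gamma_{i+1},\gamma_i,\gamma_{i+1})$ for two small arcs of that system, whose positions are $(1,\infty,0)$.

Attach to the vertex $v=w$ the object $k_v=wk_\infty$, and to $v=w\langle t_j\rangle$ the object $k_v=wk_j$. Up to $\sim$, this is well defined and equivariant for $\pi_1(\Sigma)$. To work \emph{in the frame} $w$, for a big vertex $w$, means to apply $w^{-1}$ to all objects. This changes heights and types of objects, but not the representations $H(M,N)$.

Repeated use of Lemma~\ref{lem:pingpong} gives the following. In a frame $w\neq v$, the type of $k_v$ is the label of the first edge from $w$ towards $v$, and its height is $\lfloor d(w,v)/2\rfloor$. By \eqref{eq:different}, $H(k_v,k_{v'})$ has positive height for $v\neq v'$. In particular distinct small vertices carry objects that are not related by $\sim$, so $\Gamma$ acts faithfully.

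\begin{lemma}\label{lem:dictionary}
Every system comes from a standard decomposition, with Hurwitz moves corresponding to mutations. A small arc $v$ corresponds to an exceptional object $\sim k_v$. The big arc $w$ corresponds to the big component, and the objects of $\cC$ coming from this component are the images under $w$ of those coming from $\pi^*\D(\CC^n)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:window}, Orlov's decomposition corresponds to the system obtained from the fixed one by a half twist of its small arcs. By Lemma~\ref{lem:twist}(i), mutation through an exceptional object acts by its twist or the inverse twist, as required. It remains to mutate an exceptional object through the big component. By \eqref{eq:serre} this is expressed by $\otimes\omega$ and the other twists. The same expression in loops gives the Hurwitz move, because the product of the loops is $\partial$.
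\end{proof}

\subsection{An obstruction}

A \emph{direction} $\alpha$ is a small vertex, or the attracting end of an element of $\Gamma$ acting hyperbolically on $\TT$. We say that $M$ \emph{points to $\alpha$ past} a vertex $\mu$ in two cases:
\begin{itemize}
\item $\alpha$ is a vertex and $M\sim k_\alpha$;
\item $\alpha$ is an end, and in some frame $w\neq\mu$ on the ray from $\mu$ to $\alpha$, the type of $M$ is the label of the next edge of that ray.
\end{itemize}
In the second case, Lemma~\ref{lem:pingpong} shows that in every frame on the near side of that edge, the type of $M$ is the label of the first edge towards $\alpha$.

\begin{proposition}\label{prop:tripod}
Let $v,v'$ be vertices and $\alpha$ a direction such that $(v,\alpha,v')$ is positive, with median $\mu$. Let $P\sim k_v$ and $Q\sim k_{v'}$, and let $M$ point to $\alpha$ past $\mu$. Then no exact triangle $B\to M\to A$ in $\cC$ has all of the following properties.
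\begin{enumerate}[label=\rm(\alph*)]
\item For $N,N'\in\{P,A,M,B,Q\}$, the levels of $H(N,N')$ lie in $\{0,1\}$. Only level $0$ occurs if $N\in\{P,A\}$ and $N'\in\{B,Q\}$.
\item $\hgt H(P,A)\leq\hgt H(P,M)$, and the level $0$ part of the top of $H(P,M)$ maps to zero in $H(P,A)$.
\item $\hgt H(B,Q)\leq\hgt H(M,Q)$, and the level $0$ part of the top of $H(M,Q)$ maps to zero in $H(B,Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that such a triangle exists. By (a) and \eqref{eq:dual} we have $H(B,A)^0=0$, so $H(A,A)^0\simeq H(M,A)^0$. Applying \eqref{eq:dual} again gives
\begin{equation}\label{eq:end}
\hgt H(A,A)\leq\hgt H(M,A).
\end{equation}

\emph{Step 1: in any frame where $P$ and $Q$ have different types, $\hgt A$ and $\hgt B$ are at most $\hgt M$.}
Otherwise $A$ and $B[1]$ have the same top, in a weight $a>\hgt M$. Then \eqref{eq:end} gives $\hgt H(A,A)\leq2a$, so $A$ and $B$ have a common type by Lemma~\ref{lem:type}. It differs from the type of $P$ or from that of $Q$. By \eqref{eq:different} this contradicts the inequality in (b) or in (c).

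\emph{Step 2: the case where $\mu$ is big.}
Work in the frame $\mu$ and put $a=\hgt M$. The tops of $P,M,Q$ are $W_P\otimes k_i$, $W\otimes k_j$ and $W_Q\otimes k_l$. Here $j$ is finite, and $(i,j,l)$ is decreasing by \eqref{eq:order}. Take $f,f'$ from Lemma~\ref{lem:table}(iii). Take homogeneous $\xi\in W$ and $\xi^\vee\in W^\vee$ with $\xi^\vee(\xi)=1$.

The top of $H(P,Q)$ is $W_P^\vee\otimes H'(k_i,k_l(1))\otimes W_Q$, and it has level $0$. So $W_P$ and $W_Q$ have single levels, and the levels of
\[
W_P^\vee\otimes f\otimes\xi\subset H(P,M)\quad\text{and}\quad\xi^\vee\otimes f'\otimes W_Q\subset H(M,Q)
\]
add up to zero. By (a), both are zero.

By Step~1, the natural isomorphism \eqref{eq:top} applies to the triangle $B_a\to M_a\to A_a$. By (b), the morphism $f\otimes\xi\colon k_i\to M_a(1)$ lifts to $B_a(1)$. By (c), the morphism $\xi^\vee\otimes f'\colon M_a\to k_l(1)$ vanishes on $B_a$. So their composite $f'f$ is zero, a contradiction.

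\emph{Step 3: the case where $\mu$ is small.}
If $v$ and $v'$ both have finite positions, these differ by one. Indeed $H(P,Q)$ has a single level, and Lemma~\ref{lem:pingpong} applies. The derived dual $\mathrm R\mathcal Hom(-,\cO_Z(-1))$ preserves heights, permutes types and inverts twists. It exchanges the roles of $(P,A)$ and $(Q,B)$ and negates positions. So by \eqref{eq:order} we may assume the following: $v'$ has position $0$, the position of $\alpha$ is negative or $\infty$, and that of $v$ is $1$ or $\infty$.

Work in the frame at position $0$, so that $k_\mu\sim k_j$ for some $j$. Put $a=\hgt M$. The objects $P$ and $M$ have type $j$, and $Q$ has another type. So $\hgt A,\hgt B\leq a$ by Step~1.

We claim that $\hgt H(k_j,A)\leq a$. If $P\sim k_j$, this follows from (b). Otherwise Step~1 also applies in the frame at position $1$, so both $A$ and $T_j^{-1}A$ have height at most $a$, and the claim follows. Thus $H'(k_j,A_a(1))=0$, and hence $\hgt H(M,A)\leq2a$. By \eqref{eq:end} and Lemma~\ref{lem:type}, either $A_a=0$ or $A$ has a type, which must be $j$. So the notation of \eqref{eq:ev} applies to $A$, $M$ and $B$.

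Choose a homogeneous $\xi\neq0$ in the lowest level $\lambda$ of $V(M)$. Let $\bar\xi\in V(T_j^{-1}M)$ be the corresponding element, of level $\lambda-1$. Then $e(\xi)\neq0$ and $e(\bar\xi)\neq0$. This is Lemma~\ref{lem:pingpong} if the position of $\alpha$ is negative. If $M\sim k_j$, it holds because $\xi$ is a multiple of the identity.

Let $U'$ be the top of $H(k_j,Q)$. The top of $H(M,Q)$ is $W(M)^\vee\otimes U'$. The other tops are as follows, up to shift.
\begin{itemize}
\item If $P\sim k_j$, twist all objects so that $P=k_j$. The top of $H(P,M)$ is $V(M)$, and that of $H(P,Q)$ is $U'$.
\item Otherwise let $U$ be the top of $H(T_j^{-1}P,k_j)$. The top of $H(P,M)$ is $U\otimes W(T_j^{-1}M)$, and that of $H(P,Q)$ is $U\otimes U'\{-1\}$.
\end{itemize}
Since $H(P,Q)$ has level $0$, the space $U'$ has a single level $u'$. Moreover $\xi$ in the first case, and $U\otimes e(\bar\xi)$ in the second, has level $\lambda-u'$ in $H(P,M)$. The opposite level $u'-\lambda$ occurs in $H(M,Q)$. So $u'=\lambda$ by (a).

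Now (c) says that $W(B)\to W(M)$ vanishes in level $\lambda$. So $e(\xi)$ has nonzero image in $W(A)$, and therefore $\xi$ has nonzero image in $V(A)$. If $P=k_j$, this contradicts (b).

In the remaining case, note that $W(A)^\vee\otimes U'$ is a weight space of $H(A,Q)$, which has level $0$. So $W(A)$ is concentrated in level $\lambda$. By \eqref{eq:ev}, the map $V(T_j^{-1}A)\to W(T_j^{-1}A)$ is then injective in level $\lambda-1$. Hence $e(\bar\xi)$ has nonzero image in $W(T_j^{-1}A)$. This contradicts (b) as well.
\end{proof}

\subsection{Pure directions are simple}

A direction is \emph{simple} if the geodesic ray to it from the base point has no self-intersection in $\Sigma$. The next lemma is a form of McShane's description of gaps \cite{McS98}.

\begin{lemma}\label{lem:gap}
Let $\alpha$ be a direction that is not simple. There are a system $(\gamma_1,\dots,\gamma_n)$ and an index $1\leq s<n$ with the following property. Put $y=t(\gamma_1)\cdots t(\gamma_s)$ and $y'=t(\gamma_{s+1})\cdots t(\gamma_n)$. The arcs $y^{-m}\gamma_s$ for $m\geq0$, and their limit, lie strictly to the left of $\alpha$. The arcs $y'^{\,m}\gamma_{s+1}$ for $m\geq0$, and their limit, lie strictly to its right.
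\end{lemma}

\begin{proof}
Follow the ray to its first self-intersection, and return to the base point along the initial segment. This gives a nontrivial simple loop $h$. The lifted ray passes through a point $x$ and then through $hx$. It does not lie on the axis of $h$, since the ray starts on the boundary of $\Sigma$ and does not run along it.

In the upper half-plane, normalise $h$ to be a dilation or a translation. The complete geodesic through $x$ and $hx$ is then a semicircle, disjoint from the axis of $h$ if $h$ is hyperbolic. Let $b$ be its initial endpoint. The semicircle crosses its $h$-translate, so $b,hb,\alpha$ and $h^+=\lim h^mb$ occur in this order. Also $h\neq\partial^{\pm1}$, because the semicircle meets the axis of $\partial$ at the base point. So $h$ encloses some but not all of the punctures.

Depending on the orientation of $h$, there is a system with $h=y^{-1}$ or with $h=y'$. The two cases are mirror images, so take $h=y^{-1}$. The arcs $y^{-m}\gamma_s$ converge to $h^+$ from the left, or equal $h^+$ if $s=1$. By the order just found, $\alpha$ lies strictly between $h^+$ and the $h$-translate of the base point. That translate is the endpoint of the lift of the simple loop $h$, which starts between $\gamma_s$ and $\gamma_{s+1}$. All the arcs $y'^{\,m}\gamma_{s+1}$ avoid this loop and start to its right.
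\end{proof}

We call a direction $\alpha$ \emph{pure} if, for every vertex $\mu$, some pure object points to $\alpha$ past $\mu$.

\begin{proposition}\label{prop:simple}
Every pure direction is simple.
\end{proposition}

\begin{proof}
Suppose $\alpha$ is pure and not simple, and take the system of Lemma~\ref{lem:gap}. Hurwitz moves among the first $s$ arcs, or among the others, change neither $y,y'$ nor the conclusion of that lemma. So we may assume that $\gamma_s$ is small if $s>1$, and that $\gamma_{s+1}$ is small if $s<n-1$.

Group the corresponding standard decomposition as $\langle\cL,\cR\rangle$, where $\cL$ consists of the first $s$ components. For $m\gg0$, let $P\in\cL$ and $Q\in\cR$ be the objects of level $0$ attached to $v=y^{-m}\gamma_s$ and $v'=y'^{\,m}\gamma_{s+1}$. They exist by Lemma~\ref{lem:dictionary}, since powers of $y$ and $y'$ act as full twists on the two groups of arcs. The triple $(v,\alpha,v')$ is positive, and its median $\mu$ is independent of $m\gg0$. Let $M$ be pure of level $0$ and point to $\alpha$ past $\mu$. Let $B\to M\to A$ be its triangle with $B\in\cR$ and $A\in\cL$.

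We check the conditions of Proposition~\ref{prop:tripod}. Condition (a) follows from \eqref{eq:pure} and \eqref{eq:dual}. Condition (c) is dual to (b), so we only verify (b). By (a),
\begin{equation}\label{eq:levelone}
H(N,A)^1\simeq H(N,M)^1\qquad\text{for all $N\in\cL$ of level $0$.}
\end{equation}

Suppose $s>1$. Write $\cL=\langle\cL',P\rangle=\langle P',\cL'\rangle$, so that $P'\sim k_{yv}$. Both $H(P,A)^0$ and the dual of $H(A,P')^0$ compute the image of $A$ in $\cL/\cL'$. With \eqref{eq:dual} and \eqref{eq:levelone} we get
\[
H(P,A)^0\simeq H(P',M)^1
\]
as representations of $\SL_2$. Choose a frame on the ray from $\mu$ to $\lim y^{-m}\gamma_s$. For $m\gg0$ the objects $P$ and $P'$ have the same type there, different from that of $M$, and $\hgt P'<\hgt P$. So $\hgt H(P,A)^0<\hgt H(P,M)$ by \eqref{eq:different}. Together with \eqref{eq:levelone}, this gives (b).

Suppose $s=1$. There is an $\SL_2$-invariant class $\epsilon\in H(P,P)^1$ such that composition with $\epsilon$ is a bijection $H(P,A)^0\to H(P,A)^1$. If $v$ is small, this is clear, since $A$ is a sum of shifts of $P$. If $v$ is big, Lemma~\ref{lem:dictionary} reduces us to $P,A\in\pi^*\D(\CC^n)$. We then take $\epsilon$ to be the section $p^r$ of $\omega$ in \eqref{eq:pure}, which induces an isomorphism $\pi_*\cO\simeq\pi_*\omega$. With \eqref{eq:levelone}, we obtain the inequality in (b).

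It remains to see that $\epsilon$ kills the top of $H(P,M)$. Choose a frame in which $P\sim k_i$ and $M$ has type $j\neq i$. The top is $H'(k_i,k_j(1))\otimes W$, and $\epsilon$ acts on the first factor through $q_*\epsilon$. For finite $i$ we have $q_*\epsilon=0$, because $H'(k_i,k_i)=\CC$ has level $0$. For $i=\infty$ the first factor has a single level, so the action is again zero.

Thus (a), (b) and (c) hold, contradicting Proposition~\ref{prop:tripod}.
\end{proof}

\subsection{The classification}

\begin{proposition}\label{prop:standard}
Every admissible subcategory $\cA\subset\D(X_0)$ supported on $E$ is standard.
\end{proposition}

\begin{proof}
Assume $\cA\neq0$. Put $T=T_\cA$ and $R=R_\cA$, and take $g\in\Gamma$ and $u$ from Proposition~\ref{prop:word}. For a standard subcategory $\cL$, Lemma~\ref{lem:dictionary} and \eqref{eq:product} show that $T_\cL$ acts as the product $y_\cL\in\Gamma$ of its loops. We first prove:
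\begin{equation}\label{eq:claim}
\text{there are a nonzero standard }\cL\subset\cA\text{ and an integer }b\text{ with }g=y_\cL^{\,b}.
\end{equation}

\emph{Step 1: $g$ is hyperbolic on $\TT$.}
Let $\alpha$ be its attracting end, and consider the triangles
\[
T^mi_*Rk_1\to T^mk_1\to T^{m+1}k_1 .
\]
Fix any frame. For $m\gg0$, the type of the last two objects is the label of the first edge towards $\alpha$, and the last object has larger height. So the first object has that type too. It is a direct sum of pure objects by Lemma~\ref{lem:twist}(i), and a summand of maximal height has the same type. Hence $\alpha$ is pure, and so simple.

The simple ray to $\alpha$ spirals onto the closed geodesic of $g$. That geodesic is therefore simple and disjoint from the ray. It encloses only small punctures, since $g\in\Gamma$. Follow the ray until it enters a thin collar of the geodesic, go once around, and return. We obtain a simple loop that generates the stabiliser of $\alpha$. This loop is $y_\cL^{\pm1}$ for a standard $\cL$, so $g=y_\cL^{\,b}$ with $b\neq0$.

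Let $F$ be one of the exceptional generators of $\cL$. Then $T^2F\sim T_\cL^{2b}F$ is pure. Also $RF\neq0$, because $g$ fixes no vertex. So $F\in\cA$ by Lemma~\ref{lem:twist}(ii).

\emph{Step 2: $g$ fixes a vertex.}
The group $\Gamma$ acts freely on big vertices. So $g=t(v)^b$ for a small vertex $v$ and some $b\in\ZZ$, where $v$ is arbitrary if $g=1$. Choose a frame with $k_v\sim k_j$. Then $Tk_j$ is a shift of $k_j\{u+b\}$.

We show that $Rk_j\neq0$. Suppose otherwise. Then $u+b=0$, and $k_j$ is orthogonal to all objects from $\cA$. Take a nonzero pure $A\in\cA$, and take $l\neq j$ with $H(k_l,A)\neq0$. Up to shift we have
\[
H(k_l,A)\simeq H(T^mk_l,T^mA)\simeq H(k_l,T^mA)\{-mu\}.
\]
The object $k_l$ has a finite filtration by pure objects. So by \eqref{eq:pure} and Lemma~\ref{lem:twist}(i), the levels of $H(k_l,T^mA)$ stay within bounded distance of $m$. Hence $u=1$ and $b=-1$. The natural map $k_l\to Tk_l\sim T_j^{-1}k_l$ induces a bijection on $H(k_j,-)$. Apply \eqref{eq:ev} with $a=1$. The map $e$ is zero for $k_l$, because $W(k_l)=0$. By naturality it is zero for $T_j^{-1}k_l$, which contradicts Lemma~\ref{lem:pingpong}.

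So the natural map $k_j\to Tk_j$ is not an isomorphism. If it were nonzero, it would be the class of $H(k_j,k_j)$ in degree $n+1$ and level $1$. Its cone would then have only scalar endomorphisms in $\cC$, and its pushforward to $X_0$ would have at least two levels. That is impossible, because the cone is a direct sum of pure objects. So the map is zero, and $k_v$ is a summand of $i_*Rk_v$. Thus $k_v$ is a pure object from $\cA$. By Proposition~\ref{prop:simple} the arc $v$ is simple, so it belongs to a system. This proves \eqref{eq:claim} with $\cL=\langle k_v\rangle$. It also shows that $g\neq1$, since not every arc is simple.

\emph{Step 3: $\cA=\cL$.}
In both cases $b\neq0$. If $\cA\neq\cL$, apply \eqref{eq:claim} to $\cA\cap\cL^\perp$. This gives a pure object $F\sim k_v$ from $\cA\cap\cL^\perp$, for some small vertex $v$. Then $T_\cL^{2b}F\sim T^2F$ is pure, so $R_\cL F=0$ by Lemma~\ref{lem:twist}(ii). This contradicts the fact that $H(k_{v'},k_v)\neq0$ for all vertices $v'$.
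\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on $X_0$. By Proposition~\ref{prop:standard}, the subcategory $\cA=\langle\cA_1,\dots,\cA_m\rangle$ is standard. Mutating the other components, we find a standard decomposition $\langle\cB,E'_1,\dots,E'_r\rangle$ in which a final segment generates $\cA$. Each $\cA_s$ is standard too. Replace that segment by the exceptional generators of $\cA_1,\dots,\cA_m$, and call the resulting collection $E_1,\dots,E_r$.

Each $E_i$ is attached to a small vertex $v_i$. By \eqref{eq:product} and the faithfulness of $\Gamma$, the replacement does not change the product of the loops. So, with $v_0$ the arc of $\cB$, we have $t(v_0)t(v_1)\cdots t(v_r)=\partial$.

Artin's theorem \cite[Theorem~1.9]{Bir74} says the following. If $n$ conjugates of the $n$ generators of a free group have the same product as the generators, then they are obtained from the generators by Hurwitz moves. A cusp is determined by its loop, so $(v_0,\dots,v_r)$ is a system. By Lemma~\ref{lem:dictionary}, the decomposition $\langle\cB,E_1,\dots,E_r\rangle$ is standard.
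\end{proof}

\section{Applications: decompositions of blow-ups}\label{sec:app}

In this section we use Theorem~\ref{thm:main} for all $n\geq2$, the case $n=2$ being \cite{Pir23a}. Mutating the last component of a decomposition to the front tensors it with the canonical bundle. We call this move and its inverse \emph{rotations}. They preserve supports.

\subsection{Blow-ups of points}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
The base locus $\Delta$ of $|K_X|$ is the disjoint union of the exceptional divisors and the preimage $\Delta'$ of the base locus of $|K_Y|$. Kawatani and Okawa \cite{KO15} prove the following. In any decomposition of $\D(X)$ with two components, one contains $\cO_x$ for all $x\notin\Delta$, and the other is supported on $\Delta$.

So in $\D(X)=\langle\cA_1,\dots,\cA_m\rangle$, all components but one are supported on $\Delta$. After rotations, the remaining one is $\cA_1$. For $s\geq2$, the category $\cA_s$ is the orthogonal sum of its part on $\Delta'$ and its parts on the exceptional divisors. The map $\pi$ is an isomorphism near $\Delta'$. So the parts on $\Delta'$ are $\pi^*\cB_2,\dots,\pi^*\cB_m$ for a decomposition $\D(Y)=\langle\cB_1,\dots,\cB_m\rangle$.

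Start from $\langle\pi^*\cB_1,\dots,\pi^*\cB_m,\text{ the }\cO_E(j)\rangle$. For each $E$, Theorem~\ref{thm:main} gives a standard collection whose final segments generate the parts of $\cA_2,\dots,\cA_m$ on $E$. By \eqref{eq:serre}, it is reached from $\cO_E,\dots,\cO_E(n-2)$ by mutations within the collection and by the move
\[
(F_1,\dots,F_{n-1})\mapsto(F_{n-1}\otimes\omega_X,F_1,\dots,F_{n-2})
\]
and its inverse. This move is a composite of mutations of the whole decomposition: rotate $F_{n-1}$ to the front, then mutate the component of full support past it. It does not change the components supported elsewhere on $\Delta$, since they are orthogonal to everything on $E$. Do this for each $E$. Then reorder the mutually orthogonal pieces and group them. We obtain the components $\cA_2,\dots,\cA_m$, and hence also $\cA_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
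A phantom contains no $\cO_x$ and no exceptional object, because these have nonzero classes in $K_0(X)$. So it is supported on $\Delta$, and its parts on the exceptional divisors vanish by Theorem~\ref{thm:main}. Thus it is supported on $\Delta'$ and pulled back from $Y$. If $\omega_Y$ is globally generated, then $\Delta'$ is empty and $\D(Y)$ is indecomposable \cite{KO15}. A decomposition with indecomposable components involves no grouping, so Theorem~\ref{thm:points} shows that it is a mutation of Orlov's.
\end{proof}

\subsection{Blow-ups of varieties with finite Albanese morphism}

\begin{proof}[Proof of Theorem~\ref{thm:alb}]
Since $Y$ is finite over an abelian variety, every admissible subcategory of $\D(X)$ is $Y$-linear, that is, stable under tensoring with $\pi^*\D(Y)$. This is \cite[Theorem~1.4]{Pir23b}. Linear decompositions, and their mutations, restrict along Tor-independent base changes \cite{Kuz11}.

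Let $\D(X)=\langle\cA_1,\dots,\cA_m\rangle$. Over the connected open set $Y\setminus C$, the components have disjoint supports by linearity. So all but one of them are supported on $E$. After rotations, these are $\cA_2,\dots,\cA_m$.

Let $y\in C$. Choose a smooth complete intersection $Y'\subset Y$ of dimension $c$, passing through $y$ and transverse to $C$. Then $X\times_YY'$ is the blow-up of $Y'$ at the finite set $Y'\cap C$. For a linear admissible subcategory supported on $E$, define its \emph{slice} at $y$ to be the part of its base change lying over $y$.

Two such subcategories agree exactly when the objects $\pi_*\mathrm R\mathcal Hom(A,B)$ vanish, where $A$ generates either one of them and $B$ generates the right orthogonal of the other. These objects are supported on $C$ and commute with base change to $Y'$. So the slices at $y$ agree if and only if these objects vanish near $y$. In particular, agreement of slices is an open condition on $y\in C$, and agreement of all slices implies equality.

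By a \emph{recipe} we mean a sequence of mutations followed by a grouping. A recipe can be applied both to \eqref{eq:orlov} and to the blow-up of a point in dimension $c$, compatibly with slices. By Theorem~\ref{thm:main}, for each $y\in C$ some recipe produces the slices of $\cA_2,\dots,\cA_m$ at $y$. It then does so on an open neighbourhood of $y$ in $C$. Any two such neighbourhoods meet, because $C$ is irreducible. The two recipes then give the same subcategories in the local model, and hence the same slices at every point. So a single recipe works on all of $C$. It produces $\cA_2,\dots,\cA_m$, and therefore $\cA_1$.

Finally, both $Y$ and $C$ are finite over an abelian variety, so $\D(Y)$ and $\D(C)$ are indecomposable \cite{Pir23b}. They also have nonzero Grothendieck groups. This gives the Jordan--H\"older property and the absence of phantoms.
\end{proof}

\end{document}
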